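\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[english]{babel}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\uu}{{\mathbf u}}
\newcommand{\vv}{{\mathbf v}}
\newcommand{\ww}{{\mathbf w}}
\newcommand{\zz}{{\mathbf z}}
\newcommand{\ff}{{\mathbf f}}
\newcommand{\hh}{{\mathbf h}}
\newcommand{\cc}{{\mathbf c}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\nn}{{\mathbf n}}
\newcommand{\VV}{{\mathbf V}}
\newcommand{\KK}{{\mathbf K}}
\newcommand{\BB}{{\mathbf B}}
\newcommand{\zero}{{\mathbf 0}}
\newcommand{\ph}{{\boldsymbol\varphi}}
\newcommand{\Ss}{{\mathscr S}}
\newcommand{\Ts}{{\mathscr T}}
\newcommand{\Ks}{{\mathscr K}}
\newcommand{\Os}{{\mathscr O}}
\newcommand{\Ns}{{\mathscr N}}
\newcommand{\Fs}{{\mathscr F}}
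\newcommand{\Ms}{{\mathscr M}}
\newcommand{\dv}{\mathop{\mathrm{div}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\supp}{\mathop{\mathrm{supp}}}

\begin{document}

\title{On the non-uniqueness of steady Navier--Stokes flows\\ in the plane\footnote{2020 {\it Mathematics Subject Classification}: 76D05, 35Q30, 76D03. {\it Key words}: stationary Navier--Stokes equations, finite Dirichlet integral, non-uniqueness, potential vortex.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the stationary Navier--Stokes system in the whole plane, with a smooth compactly supported force and zero velocity at infinity. We prove that every rotation invariant force whose torque exceeds $16\sqrt3\,\pi\nu^2$ drives a continuum of pairwise non-congruent solutions with finite Dirichlet integral, which accumulate at the radial solution. Without any symmetry, we prove that a force with zero resultant and such a torque always drives a solution which vanishes at infinity and is not asymptotic to the corresponding potential vortex.
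\end{abstract}

\section{Introduction}

Let $\ff\in C_0^\infty(\R^2)$. A steady plane flow driven by the force $\ff$ is a solution to the system
\begin{equation}\label{NS}
\begin{array}{r@{}l}
-\Delta\uu+\uu\cdot\nabla\uu+\nabla p&{}=\ff\qquad\hbox{in }\R^2,\\[2pt]
\dv\uu&{}=0\qquad\hbox{in }\R^2,
\end{array}
\end{equation}
such that
\begin{equation}\label{inf}
\lim_{|x|\to\infty}\uu(x)=\uu_0,
\end{equation}
where $\uu_0$ is a given vector. We have scaled the viscosity $\nu$ to one. A solution to (\ref{NS}) with
\begin{equation}\label{D}
\int_{\R^2}|\nabla\uu|^2dx<\infty
\end{equation}
is called a {\it $D$-solution}. Every $D$-solution is smooth. Put $x^\perp=(-x_2,x_1)$ and denote by
\[
\Fs=\int_{\R^2}\ff\,dx,\qquad \Ms=\int_{\R^2}x^\perp\cdot\ff\,dx
\]
the resultant and the torque of the force. The rescaling $\uu\mapsto\lambda\uu(\lambda x)$ preserves both $\Ms$ and the condition $\Fs=\zero$, so we always assume that $\ff$ is supported in the open unit disk.

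The theory of $D$-solutions goes back to J.~Leray \cite{Ler}, who treated exterior domains. Their behavior at infinity was studied by D.~Gilbarg and H.~Weinberger \cite{GW} and by C.~Amick \cite{Am}. M.~Korobkov, K.~Pileckas and R.~Russo \cite{KPR1,KPR2} proved that every $D$-solution is bounded and tends uniformly to some vector $\uu_\infty$. In the whole plane, J.~Guillod and P.~Wittwer \cite{GuW2} constructed for $\Fs=\zero$ a $D$-solution with any prescribed mean value over a fixed disk. J.~Guillod, M.~Korobkov and X.~Ren \cite{GKR} obtained $D$-solutions for arbitrary $\Fs$. They verified (\ref{inf}) when $|\uu_0|$ is large in terms of $\ff$, and also when $\Fs=\uu_0=\zero$.

Uniqueness is known only in perturbative regimes, see \cite{GKR,GuW2,Wat} and, for the flow past an obstacle, \cite{KR}. The two free parameters in \cite{GuW2} are naturally thought of as standing for the two components of $\uu_0$. One would then expect condition (\ref{inf}) to remove this freedom, even for large forces. The known counterexamples to uniqueness are of a different kind. Hamel's solutions \cite[Section XII.2]{Ga}, and their perturbations found by Z.~Guo and M.~Hillairet \cite{GH}, live in an exterior domain and require a nonzero flux through the boundary. The solutions of M.~Fujii \cite{Fu} belong to the rough class $L^2(\R^2)$. For smooth forces with $\Fs=\zero$, the computations in \cite[Section 5.4.2]{Gu} display a behavior which is attributed there either to non-uniqueness or to numerical error. To our knowledge the following question has remained open.

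\medskip
{\it Is a $D$-solution to {\rm(\ref{NS})--(\ref{inf})} unique, or at least isolated, when the force is smooth and compactly supported?}
\medskip

We answer it in the negative, already for the simplest forces. Put
\[
\hh(x)=\frac{x^\perp}{|x|^2},\qquad \mu=\frac{\Ms}{4\pi}.
\]
We call $\ff$ {\it radial} if $\ff(x)=\phi(|x|^2)\,x^\perp$ with a smooth function $\phi$. In this case $\Fs=\zero$, and (\ref{NS}) has the explicit solution
\begin{equation}\label{V}
\VV(x)=\hh(x)\int_0^{|x|}\omega_0(s)\,s\,ds,\qquad \omega_0(s)=\int_s^\infty\phi(t^2)\,t\,dt,
\end{equation}
which coincides with the potential vortex $\mu\hh$ for $|x|\ge1$. For any force with $\Fs=\zero$, we say that a $D$-solution $\uu$ is {\it vortex-like} if
\begin{equation}\label{vl}
\uu(x)=\mu\hh(x)+o(|x|^{-1})\qquad\hbox{as }|x|\to\infty.
\end{equation}
Our only assumption on the size of the force is
\begin{equation}\label{fast}
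|\mu|>4\sqrt3,\qquad\hbox{i.e.,}\qquad|\Ms|>16\sqrt3\,\pi.
\end{equation}
This threshold was found by M.~Hillairet and P.~Wittwer \cite{HW}, who constructed solutions close to $\mu\hh$ outside a disk; see also \cite{GuW1}. It is equivalent to
\[
\sigma:={\rm Re}\sqrt{1+i\mu}=\Bigl(\frac{1+\sqrt{1+\mu^2}}{2}\Bigr)^{1/2}>2.
\]
Put $\delta_*=\min\{\sigma-2,1\}$ and $X=L^2(\R^2;e^{-|x|}dx)$. Our main result is the following.

\begin{Theorem}\label{T1}
{\sl Let $\ff$ be radial and let {\rm(\ref{fast})} hold. Then there is a set $\Ks$ of $D$-solutions to {\rm(\ref{NS})}, compact and connected in $X$, such that

{\rm(i)} $\VV\in\Ks$, and every element of $\Ks$ tends to zero at infinity;

{\rm(ii)} every $\uu\in\Ks$ which is sufficiently close to $\VV$ satisfies
\[
\uu(x)-\VV(x)=O(|x|^{-1-\delta})\qquad\hbox{for all }\delta<\delta_*;
\]

{\rm(iii)} $\Ks$ contains a solution which is not vortex-like.}
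\end{Theorem}

\begin{Corollary}\label{C1}
{\sl Under the assumptions of Theorem~\ref{T1}, problem {\rm(\ref{NS})--(\ref{inf})} with $\uu_0=\zero$ has a family of non-radial $D$-solutions $\uu_\varepsilon$, $0<\varepsilon<\varepsilon_0$, no two of which differ by a rotation, such that
\[
\|\uu_\varepsilon-\VV\|_{L^2(\R^2)}+\|\uu_\varepsilon-\VV\|_{L^\infty(\R^2)}\to0\qquad\hbox{as }\varepsilon\to0.
\]}
\end{Corollary}

Thus uniqueness is not restored by prescribing the leading term at infinity, nor by requiring closeness to $\VV$. In particular, $\VV$ is not asymptotically stable with respect to small perturbations of finite energy. No condition on the profile $\phi$ is needed besides (\ref{fast}), and the non-uniqueness is not confined to a discrete set of bifurcation values of the amplitude.

The second theorem requires no symmetry.

\begin{Theorem}\label{T2}
{\sl Let $\Fs=\zero$ and let {\rm(\ref{fast})} hold. Then {\rm(\ref{NS})} has a $D$-solution which tends to zero at infinity and is not vortex-like.}
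\end{Theorem}

\begin{Corollary}\label{C2}
{\sl Let $\vv$ be any smooth solenoidal field in $\R^2$ which coincides with $\mu\hh$ outside a disk, where $|\mu|>4\sqrt3$. Then $\vv$ solves {\rm(\ref{NS})} with a smooth compactly supported force, and this force drives another $D$-solution vanishing at infinity.}
\end{Corollary}

Both theorems rest on a rigidity property proved in Section~\ref{S3}: a $D$-solution which is close to a vortex-like one on a large disk is itself vortex-like. In particular, its limit at infinity is forced to be zero. On the other hand, system (\ref{NS}) alone always has two degrees of freedom. In Section~\ref{S4} we use the Borsuk--Ulam theorem for circle actions to show that this freedom persists in every neighborhood of $\VV$. Since it cannot be spent on changing the limit, it produces non-uniqueness.

We do not know whether the constant in (\ref{fast}) is optimal. Our results say nothing about forces which are small in scale invariant norms, or about forces with $\Fs\ne\zero$.

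\section{Notation and preliminary facts}\label{S2}

From now on $\Fs=\zero$. We write $B_r=\{|x|<r\}$, $S_r=\partial B_r$ and $\nabla^\perp=(-\partial_2,\partial_1)$. By $\bar\uu(r)$ we denote the mean value of $\uu$ over $S_r$, and by $\omega=\partial_1u_2-\partial_2u_1$ the vorticity. For solenoidal fields,
\begin{equation}\label{id}
\Delta\uu=\nabla^\perp\omega,\qquad \uu\cdot\nabla\uu=\omega\uu^\perp+\tfrac12\nabla|\uu|^2.
\end{equation}
Hence a solution to (\ref{NS}) and its head pressure $\Phi=p+\frac12|\uu|^2$ satisfy
\begin{equation}\label{bern}
\nabla\Phi=(\nabla\omega-\omega\uu)^\perp,\qquad\Delta\omega=\uu\cdot\nabla\omega\qquad\hbox{for }|x|\ge1.
\end{equation}

We need two known results.

\begin{Theorem}\label{known}
{\sl Let $\uu$ be a $D$-solution to {\rm(\ref{NS})}. Then

{\rm(i)} $\omega(x)\to0$ as $|x|\to\infty$ {\rm(see \cite{GW})};

{\rm(ii)} $\uu$ is bounded and tends uniformly to a vector $\uu_\infty$ {\rm(see \cite{KPR1,KPR2})};

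{\rm(iii)} if $\uu_\infty\ne\zero$, then $\uu-\uu_\infty\in L^q(\R^2)$ for all $q>3$ {\rm(see \cite{Sa} and \cite[Sections XII.7--8]{Ga})}.}
\end{Theorem}

\begin{Theorem}[the first basic estimate of \cite{GKR}]\label{basic}
{\sl Let $\uu$ solve the unforced Navier--Stokes system in the annulus $r_1\le|x|\le r_2$, and let $D$ be its Dirichlet integral there. Put $m=\max\{|\bar\uu(r_1)|,|\bar\uu(r_2)|\}$. If $m>0$, then
\[
|\bar\uu(r_1)-\bar\uu(r_2)|\le C_*\Bigl(1+\frac1{r_1m}\Bigr)\sqrt D
\]
with an absolute constant $C_*$.}
\end{Theorem}

The left-hand side does not exceed $2m$. So either it is at most $1/r_1$, or $1/(r_1m)\le2$. In both cases
\begin{equation}\label{be}
|\bar\uu(r_1)-\bar\uu(r_2)|\le 3C_*\sqrt D+\frac1{r_1}.
\end{equation}

\begin{Lemma}\label{Leq}
{\sl Let $\uu$ be a $D$-solution which is vortex-like or has $\uu_\infty\ne\zero$. Then
\begin{equation}\label{EE}
\int_{\R^2}|\nabla\uu|^2dx=\int_{\R^2}\ff\cdot\uu\,dx.
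\end{equation}}
\end{Lemma}

\proof In both cases $\ww=\uu-\uu_\infty\in L^4(\R^2)$. Put $A_R=B_{2R}\setminus\overline B_R$. By the H\"older inequality,
\[
\gamma_R:=R^{-1}\|\ww\|^2_{L^2(A_R)}\le C\|\ww\|^2_{L^4(A_R)}\to0\qquad\hbox{as }R\to\infty.
\]
Let $\chi_R$ be a standard cut-off function, equal to one on $B_R$ and supported in $B_{2R}$. By Bogovskii's theorem \cite[Section III.3]{Ga}, there is $\mathbf g\in W^{1,2}_0(A_R)$ with $\dv\mathbf g=\ww\cdot\nabla\chi_R$ and $\|\nabla\mathbf g\|_{L^2}\le CR^{-1}\|\ww\|_{L^2(A_R)}$. Test (\ref{NS}) with $\chi_R\ww-\mathbf g$ and integrate by parts in the convective term. Since $\Fs=\zero$, for $R\ge1$ we get
\[
\Bigl|\int\chi_R|\nabla\uu|^2dx-\int\ff\cdot\uu\,dx\Bigr|\le C\|\nabla\uu\|_{L^2}\Bigl(\frac{\gamma_R}{R}\Bigr)^{1/2}+C\|\uu\|_{L^\infty}\gamma_R.
\]
The right-hand side tends to zero. \qed

\medskip

Denote by $\Ss$ the set of all $D$-solutions to (\ref{NS}) which satisfy the energy inequality
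\begin{equation}\label{EI}
\int_{\R^2}|\nabla\uu|^2dx\le\int_{\R^2}\ff\cdot\uu\,dx.
\end{equation}
Since $\Fs=\zero$, the Poincar\'e inequality in $B_1$ shows that (\ref{EI}) implies
\begin{equation}\label{A}
\|\nabla\uu\|_{L^2(\R^2)}\le A,
\end{equation}
where $A$ depends only on $\ff$. Next, for any field and any $R\ge1$,
\[
\|\uu-\bar\uu(1)\|_{L^2(B_R)}\le CR^2\|\nabla\uu\|_{L^2(\R^2)}.
\]
Therefore a sequence satisfying (\ref{A}) is bounded in $X$ if and only if the means $\bar\uu(1)$ are bounded. In that case a subsequence converges in $X$ and in $L^4_{\rm loc}$, and its gradients converge weakly in $L^2$. This convergence preserves (\ref{EI}) and the weak form of (\ref{NS}). Consequently, $\Ss$ is closed in $X$ and its bounded closed subsets are compact. By interior regularity, a sequence in $\Ss$ which converges in $X$ converges also in $C^1_{\rm loc}(\R^2)$.

\begin{Lemma}\label{Llim}
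{\sl Let $\cc_k\to\cc$ in $\R^2$, and let $\uu_k$ be a sequence of one of the following two types:

{\rm(a)} $\uu_k\in\Ss$ and $\uu_k$ tends to $\cc_k$ at infinity;

{\rm(b)} $\uu_k$ solves {\rm(\ref{NS})} in $B_{\rho_k}$ with the boundary value $\cc_k$, where $\rho_k\to\infty$, and $\uu_k=\cc_k$ outside $B_{\rho_k}$.

\noindent Then a subsequence converges in $X$ to some $\vv\in\Ss$. If $\vv$ is vortex-like or $\vv_\infty\ne\zero$, then $\vv_\infty=\cc$.}
\end{Lemma}

\proof In case (b), testing with $\uu_k-\cc_k$ gives (\ref{EE}). Thus (\ref{EI}) and (\ref{A}) hold in both cases. Put $\rho_k=\infty$ in case (a), and let $r_2\to\rho_k$ in (\ref{be}). We obtain
\begin{equation}\label{be2}
|\bar\uu_k(r)-\cc_k|\le3C_*\|\nabla\uu_k\|_{L^2(|x|>r)}+\frac1r,\qquad 1\le r<\rho_k.
\end{equation}
With $r=1$, this gives the first assertion. Under the additional assumption, $\vv$ satisfies (\ref{EE}) by Lemma~\ref{Leq}, so along the subsequence
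\[
\limsup_{k\to\infty}\int|\nabla\uu_k|^2dx\le\int\ff\cdot\vv\,dx=\int|\nabla\vv|^2dx.
\]
Hence $\nabla\uu_k\to\nabla\vv$ strongly in $L^2(\R^2)$. It remains to let first $k\to\infty$ and then $r\to\infty$ in (\ref{be2}). \qed

\section{Persistence of a fast vortex}\label{S3}

The aim of this section is to prove the following statement.

\begin{Theorem}\label{T3}
{\sl Let {\rm(\ref{fast})} hold and let $0<\delta<\delta_*$. Suppose that $\uu_k\in\Ss$ converge in $X$ to a vortex-like solution $\vv$. Then there is a constant $C$ such that, for all sufficiently large $k$,
\begin{equation}\label{trap}
|\uu_k(x)-\mu\hh(x)|\le C|x|^{-1-\delta}\qquad\hbox{for }|x|\ge1.
\end{equation}}
\end{Theorem}

No information about the limits of $\uu_k$ at infinity is assumed here.

\subsection{Decay of the vorticity}

For a $D$-solution $\uu$ put $m(r)=\max_{S_r}|\omega|$. By (\ref{bern}), Theorem~\ref{known}\,(i) and the maximum principle,
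\begin{equation}\label{mono}
m(r)=\sup_{|x|\ge r}|\omega(x)|\qquad\hbox{for }r\ge1.
\end{equation}
The next lemma is proved by integration over closed level curves, a device which is applied to the head pressure in \cite{KPR1}.

\begin{Lemma}\label{Lzero}
{\sl The vorticity of a $D$-solution has a zero on every circle $S_r$, $r\ge1$.}
\end{Lemma}

\proof Suppose, say, that $\omega>0$ on $S_r$. By the Morse--Sard theorem we can choose a regular value $t$ of $\omega$ with $0<t<\min_{S_r}\omega$. Since $\omega\to0$ at infinity, the set $\{|x|>r:\ \omega(x)=t\}$ is nonempty and compact. So it contains a smooth closed curve $S$, on which $\nabla\omega\cdot\nn$ does not vanish. The function $\Phi$ is single valued and $\uu$ is solenoidal in the whole plane. Hence, integrating (\ref{bern})$_1$ along $S$, we get
\[
\int_S\nabla\omega\cdot\nn\,ds=t\int_S\uu\cdot\nn\,ds=0,
\]
which is impossible. \qed

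\begin{Lemma}\label{Ldec}
{\sl Let $0<\beta<\sigma$. There are numbers $\eta\in(0,1)$ and $L\ge\Lambda\ge2$, depending only on $\mu$ and $\beta$, with the following property. If $\uu$ is a $D$-solution, $\rho\ge1$ and
\[
|x|\,|\uu(x)-\mu\hh(x)|\le\eta\qquad\hbox{for }\rho\le|x|\le L\rho,
\]
then $m(\Lambda\rho)\le\Lambda^{-\beta}m(\rho)$.}
\end{Lemma}

\proof Consider first a solution to
\begin{equation}\label{lin}
\Delta\zeta=\mu\hh\cdot\nabla\zeta,\qquad|\zeta|\le1\qquad\hbox{in }\{|x|>1\},
\end{equation}
which has a zero on every circle $S_r$, $r>1$. As in \cite{HW}, we expand it in a Fourier series. The coefficients are bounded solutions to
\[
\zeta_n''+\frac1r\,\zeta_n'-\frac{n^2+in\mu}{r^2}\,\zeta_n=0.
\]
Thus $\zeta_0$ is a constant, and for $n\ne0$ we have $\zeta_n=a_nr^{-\lambda_n}$, where $|a_n|\le1$, $\lambda_n=\sqrt{n^2+in\mu}$ and
\[
{\rm Re}\,\lambda_n=\Bigl(\frac{n^2+\sqrt{n^4+n^2\mu^2}}2\Bigr)^{1/2}\ge\max\{|n|,\sigma\}.
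\]
It follows that $|\zeta-\zeta_0|\le C_0r^{-\sigma}$ for $r\ge2$, where $C_0=\sum_{n\ne0}2^{\sigma-{\rm Re}\lambda_n}$. Since $\zeta$ has zeros on arbitrarily large circles, $\zeta_0=0$. Fix $\Lambda\ge2$ with $C_0\Lambda^{-\sigma}<\Lambda^{-\beta}$. Then
\begin{equation}\label{lin2}
\max_{S_\Lambda}|\zeta|<\Lambda^{-\beta}.
\end{equation}

Suppose that with this $\Lambda$ the assertion fails for $\eta=1/j$, $L=j$ and all large $j$. Let $\uu_j$, $\omega_j$, $m_j$, $\rho_j$ be the corresponding objects, so that $m_j(\rho_j)>0$. Put
\[
\zeta^j(x)=\frac{\omega_j(\rho_jx)}{m_j(\rho_j)},\qquad\ww_j(x)=\rho_j\uu_j(\rho_jx).
\]
In $\{|x|>1\}$ we have $\Delta\zeta^j=\ww_j\cdot\nabla\zeta^j$, and $|\zeta^j|\le1$ by (\ref{mono}). Moreover, $\ww_j\to\mu\hh$ locally uniformly. By interior $W^{2,q}$ estimates, a subsequence of $\zeta^j$ converges in $C^1_{\rm loc}$ to a solution $\zeta$ of (\ref{lin}). By Lemma~\ref{Lzero}, $\zeta$ has a zero on every circle. But $\max_{S_\Lambda}|\zeta|\ge\Lambda^{-\beta}$, contrary to (\ref{lin2}). \qed

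\subsection{The balance of force and torque}

Fix a smooth radial function $\chi$, equal to one on $B_{1/2}$ and supported in $B_1$. For a vector $\ee$, let $\ell$ be the linear function with $\nabla^\perp\ell=\ee$, and put
\[
\ph_\ee=\nabla^\perp(\chi\ell),\qquad\ph_*=\nabla^\perp\bigl(\tfrac12\chi|x|^2\bigr).
\]
In $B_{1/2}$ these fields are equal to $\ee$ and $x^\perp$, respectively. For each of them define
\[
N(\ww,\ph)=-\int_{1/2<|x|<1}\bigl(\ww\cdot\Delta\ph+(\ww\cdot\nabla\ph)\cdot\ww\bigr)\,dx.
\]
The integrand vanishes identically in $B_{1/2}$. Therefore, if $\ww$ is smooth and solenoidal in $B_1$, then
\begin{equation}\label{N}
N(\ww,\ph)=\int_{B_1}(-\Delta\ww+\ww\cdot\nabla\ww)\cdot\ph\,dx.
\end{equation}

\begin{Lemma}\label{Lforce}
{\sl {\rm(i)} If $\uu$ solves {\rm(\ref{NS})}, $R\ge2$ and $\ww(x)=R\uu(Rx)$, then
\[
N(\ww,\ph_\ee)=0,\qquad N(\ww,\ph_*)=4\pi\mu.
\]

{\rm(ii)} For any $a\in\R$ and $\BB\in\R^2$,
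\[
N(\BB+a\hh,\ph_\ee)=2\pi a\,\BB^\perp\cdot\ee,\qquad N(\BB+a\hh,\ph_*)=4\pi a.
\]}
\end{Lemma}

\proof The field $\ww$ solves (\ref{NS}) with the force $R^3\ff(Rx)$. This force is supported in $B_{1/2}$ and has zero resultant and torque $\Ms$. So (i) follows from (\ref{N}).

Assertion (ii) is a form of the Kutta--Joukowski law. Let $\tilde\hh$ be a smooth rotation invariant azimuthal field which is equal to $\hh$ outside $B_{1/2}$. Its vorticity $\tilde\omega$ is radial, vanishes outside $B_{1/2}$ and has integral $2\pi$. By (\ref{N}) and (\ref{id}),
\[
N(\BB+a\hh,\ph)=\int_{B_{1/2}}\bigl(-a\nabla^\perp\tilde\omega+a\tilde\omega(\BB+a\tilde\hh)^\perp\bigr)\cdot\ph\,dx.
\]
For $\ph=\ee$ only the term with $\BB$ contributes. For $\ph=x^\perp$ only the first term contributes, and it equals $-a\int x\cdot\nabla\tilde\omega\,dx=4\pi a$. \qed

\subsection{Proof of Theorem~\ref{T3}}

Choose $\delta'\in(\delta,\delta_*)$ and take $\eta,\Lambda,L$ from Lemma~\ref{Ldec} with $\beta=2+\delta'$. Below, $C$ denotes constants which do not depend on $k$ and $R$.

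Since $\vv$ is vortex-like, there is $R_0\ge2$ such that $|x|\,|\vv-\mu\hh|\le\eta/2$ for $|x|\ge R_0$. For large $k$ put
\[
R_k=\sup\bigl\{R\ge R_0:\ |x|\,|\uu_k-\mu\hh|\le\eta\ \hbox{ for }R_0\le|x|\le R\bigr\}.
\]
The value $R_k=\infty$ is allowed. As $\uu_k\to\vv$ locally uniformly, $R_k\to\infty$. We shall show that in fact $R_k=\infty$ for large $k$.

\medskip
{\sc Step 1}. The vorticities $\omega_k$ are uniformly bounded in $\R^2$, by (\ref{mono}) and the convergence in $C^1_{\rm loc}$. Let $LR_0\le r\le R_k$, and let $j\ge1$ be the largest integer with $\Lambda^{j-1}LR_0\le r$. Then $r/L<\Lambda^jR_0\le r$. Lemma~\ref{Ldec} applies with $\rho=R_0,\Lambda R_0,\dots,\Lambda^{j-1}R_0$, and together with (\ref{mono}) it gives
\[
m_k(r)\le m_k(\Lambda^jR_0)\le\Lambda^{-j\beta}m_k(R_0)\le Cr^{-\beta}.
\]
Now let $R$ be any finite number with $2R_0\le R\le R_k$. Using (\ref{mono}) once more, we obtain
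\begin{equation}\label{om}
|\omega_k(y)|\le C(1+|y|)^{-2-\delta'}\ \hbox{ for }|y|\le R,\qquad|\omega_k(y)|\le CR^{-2-\delta'}\ \hbox{ for }|y|\ge R.
\end{equation}

\medskip
{\sc Step 2}. Put $\KK=\hh/(2\pi)$. Since $\nabla\uu_k\in L^2(\R^2)$, the Biot--Savart law holds in the form
\[
\uu_k(x)=\uu_k(0)+\int_{\R^2}\bigl(\KK(x-y)-\KK(-y)\bigr)\omega_k(y)\,dy.
\]
Indeed, the difference of the two sides is harmonic, has a square integrable gradient, and vanishes at the origin. We rewrite this identity as
\[
\uu_k(x)=\bb+a\hh(x)+I_1(x)+I_2(x),\qquad a=\frac1{2\pi}\int_{B_R}\omega_k\,dy,
\]
where $\bb$ is a constant vector, depending on $k$ and $R$, and
\[
I_1=\int_{|y|<R}\bigl(\KK(x-y)-\KK(x)\bigr)\omega_k\,dy,\qquad
I_2=\int_{|y|>R}\bigl(\KK(x-y)-\KK(-y)\bigr)\omega_k\,dy.
\]

Let $R/2\le|x|\le R$. By (\ref{om}), the region $R/4<|y|<2R$ contributes at most $CR^{-1-\delta'}$ to $I_1$ and $I_2$. For $|y|\le R/4$, the kernel of $I_1$ is bounded by $C|y|R^{-2}$. Since $\delta'<1$, this region also contributes at most $CR^{-1-\delta'}$. For $|y|\ge2R$, the kernel of $I_2$ is bounded by $CR|y|^{-2}$. We use (\ref{om}) for $2R\le|y|\le R^3$, and the H\"older inequality with (\ref{A}) for $|y|\ge R^3$. Altogether,
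\[
|I_1|+|I_2|\le CR^{-1-\delta'}\log R+CR^{-2}\le CR^{-1-\delta}.
\]
Thus the field $\ww(x)=R\uu_k(Rx)$ and the vector $\BB=R\bb$ satisfy
\begin{equation}\label{appr}
|\ww-\BB-a\hh|\le CR^{-\delta}\qquad\hbox{for }\tfrac12\le|x|\le1.
\end{equation}
Here $|a|\le C$ by (\ref{om}). By the definition of $R_k$, we have $|\ww|\le C$ in this annulus, and hence $|\BB|\le C$.

\medskip
{\sc Step 3}. The functional $N$ contains no derivatives of its first argument. Therefore (\ref{appr}) gives
\[
|N(\ww,\ph)-N(\BB+a\hh,\ph)|\le CR^{-\delta}
\]
for $\ph=\ph_*$ and for $\ph=\ph_\ee$ with $|\ee|=1$. By Lemma~\ref{Lforce},
\[
|a-\mu|+|a|\,|\BB|\le CR^{-\delta}.
\]
Since $\mu\ne0$, there is $R_*\ge2R_0$, independent of $k$, such that $|\BB|\le CR^{-\delta}$ whenever $R\ge R_*$. Returning to (\ref{appr}), we conclude that
\begin{equation}\label{fin}
|x|\,|\uu_k(x)-\mu\hh(x)|\le C|x|^{-\delta}\qquad\hbox{for }R_*\le|x|\le R_k.
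\end{equation}

If $R_k$ is finite, then by its definition the left-hand side of (\ref{fin}) equals $\eta$ at some point of $S_{R_k}$. For large $k$ this contradicts (\ref{fin}), because $R_k\to\infty$. Hence $R_k=\infty$ for large $k$, and (\ref{fin}) gives (\ref{trap}) for $|x|\ge R_*$. For $1\le|x|\le R_*$, estimate (\ref{trap}) follows from the locally uniform convergence. \qed

\medskip

Denote by $\Ts$ the set of all vortex-like solutions. By Lemma~\ref{Leq}, $\Ts\subset\Ss$.

\begin{Lemma}\label{LT}
{\sl Let {\rm(\ref{fast})} hold. Then

{\rm(i)} $\Ts$ is relatively open in $\Ss$;

{\rm(ii)} every $\uu\in\Ts$ satisfies $\uu-\mu\hh=O(|x|^{-1-\delta})$ for all $\delta<\delta_*$;

{\rm(iii)} the closure $\overline\Ts$ in $X$ is compact, and its elements tend to zero at infinity.}
\end{Lemma}

\proof Assertion (i) follows from Theorem~\ref{T3}, and (ii) is the same theorem for a constant sequence. By Lemma~\ref{Llim} with $\cc_k=\zero$, every sequence in $\Ts$ has a subsequence converging in $X$, and its limit $\vv$ cannot have $\vv_\infty\ne\zero$. This proves (iii). \qed

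\section{The continuum of solutions: proof of Theorem~\ref{T1}}\label{S4}

In this section $\ff$ is radial. The group of rotations acts on vector fields by
\[
(T_\theta\uu)(x)=Q_\theta\,\uu(Q_\theta^{-1}x),
\]
where $Q_\theta$ is the rotation through the angle $\theta$. This action is continuous and isometric on $X$. It preserves $\ff$, $\VV$, $\Ss$ and $\Ts$.

\subsection{Two results from topology}

The first is the Borsuk--Ulam theorem for circle actions, due to E.~Fadell, S.~Husseini and P.~Rabinowitz.

\begin{Theorem}[see \cite{FHR}]\label{BU}
{\sl Let the circle group act orthogonally on a finite dimensional Euclidean space $E$, and let $E_0$ be the subspace of fixed vectors. Let $E'$ be an invariant subspace with $E_0\subset E'\ne E$, and let $O\subset E$ be a bounded invariant open neighborhood of the origin. If $G:\partial O\to E'$ is continuous, equivariant, and equal to the identity on $E_0\cap\partial O$, then $G$ has a zero.}
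\end{Theorem}

The second is a classical separation lemma.

\begin{Lemma}[see {\cite[Chapter I]{Wh}}]\label{Why}
{\sl Let $Z$ be a compact metric space. If a connected component $K$ of $Z$ is contained in an open set $U\subset Z$, then there is a set $Y$, both open and closed in $Z$, with $K\subset Y\subset U$.}
\end{Lemma}

\subsection{The radial solution cannot be enclosed}

The next lemma holds for every value of the torque.

\begin{Lemma}\label{Lsep}
{\sl Let $\Os\subset X$ be a bounded, open, rotation invariant set containing $\VV$. Then $\partial\Os\cap\Ss\ne\emptyset$.}
\end{Lemma}

\proof We use a Galerkin scheme in which the value of the velocity at infinity is an additional unknown. Let $\chi$ be the cut-off function from Section~\ref{S3}, and let $W_n$ be the linear span of the fields
\[
\nabla^\perp\bigl(\chi(x/j)P(x)\bigr),\qquad j=1,\dots,n,
\]
where $P$ runs over the polynomials of degree at most $n$. The spaces $W_n$ are finite dimensional, nested and rotation invariant. We equip them with the scalar product $\langle\zz,\ph\rangle=\int\nabla\zz:\nabla\ph\,dx$. By the Weierstrass theorem, every smooth compactly supported solenoidal field is a $C^1$-limit of elements of $\bigcup_nW_n$ whose supports lie in a fixed disk.

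On $E=W_n\times\R^2$ the rotations act by $(\zz,\cc)\mapsto(T_\theta\zz,Q_\theta\cc)$. Identify $W_n$ with $E'=W_n\times\{\zero\}$, and define $G:E\to E'$ by
\[
\langle G(\zz,\cc),\ph\rangle=\langle\zz,\ph\rangle+\int\bigl((\cc+\zz)\cdot\nabla\zz-\ff\bigr)\cdot\ph\,dx\qquad\forall\ph\in W_n.
\]
This map is continuous and equivariant. If $G(\zz,\cc)=0$, then the choice $\ph=\zz$ and the condition $\Fs=\zero$ show that $\uu=\cc+\zz$ satisfies (\ref{EE}), and hence (\ref{A}). We call such $\uu$ an {\it approximate solution}. By the compactness facts of Section~\ref{S2}, any sequence of approximate solutions with $n\to\infty$ which is bounded in $X$ has a subsequence converging in $X$ to an element of $\Ss$.

The fixed vectors of $E$ are the pairs $(\zz,\zero)$ in which $\zz$ has a radial stream function. For them $\zz\cdot\nabla\zz$ is a gradient, so
\begin{equation}\label{fix}
G(\zz,\zero)=\zz-\zz_n\qquad\hbox{on }E_0.
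\end{equation}
Here $\zz_n\in W_n$ is defined by $\langle\zz_n,\ph\rangle=\int\ff\cdot\ph\,dx$ for all $\ph\in W_n$. It is rotation invariant and is an approximate solution.

We claim that $\zz_n\to\VV$ in $X$. Since $\bar\zz_n(1)=\zero$, the sequence is precompact, and each of its limit points is a rotation invariant element of $\Ss$. The convective term of such a solution is a gradient. So its vorticity differs from that of $\VV$ by a harmonic function in $L^2(\R^2)$, that is, by zero. A smooth rotation invariant solenoidal field is determined by its vorticity, and the claim follows.

Now put
\[
O_n=\bigl\{(\zz,\cc)\in E:\ \cc+\zz\in\Os,\ \|\nabla\zz\|_{L^2}<A+1\bigr\}.
\]
This set is open and invariant. It is bounded, because $W_n$ is finite dimensional and $\Os$ is bounded. For large $n$ it contains the fixed vector $(\zz_n,\zero)$. After we move the origin to this vector, (\ref{fix}) says that $G$ is the identity on $E_0$. Since $E_0\subset E'\ne E$, Theorem~\ref{BU} provides a zero $(\zz,\cc)$ of $G$ on $\partial O_n$. By (\ref{A}) we have $\|\nabla\zz\|_{L^2}<A+1$, so necessarily $\cc+\zz\in\partial\Os$.

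Thus for every large $n$ there is an approximate solution on the bounded closed set $\partial\Os$. A limit point of these solutions belongs to $\partial\Os\cap\Ss$. \qed

\subsection{End of the proof}

{\bf Proof of Theorem~\ref{T1}.} Clearly $\VV\in\Ts$. Let $\Ks$ be the connected component of $\VV$ in $\overline\Ts$. By Lemma~\ref{LT}, the set $\Ks$ is compact and has properties (i) and (ii).

Suppose that (iii) is false, i.e., $\Ks\subset\Ts$. By Lemmas~\ref{LT} and~\ref{Why}, there is a set $Y$, open and closed in $\overline\Ts$, with $\Ks\subset Y\subset\Ts$. This set is compact. It is open in $\Ts$, and hence also in $\Ss$. Therefore the set
\[
\Ns=\bigcup_\theta T_\theta Y
\]
is compact, rotation invariant and open in $\Ss$. Since $\Ss\setminus\Ns$ is closed in $X$, there is $d>0$ such that every element of $\Ss\setminus\Ns$ is at distance at least $2d$ from $\Ns$. The set
\[
\Os=\{\uu\in X:\ \dist(\uu,\Ns)<d\}
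\]
is bounded, open and invariant, and it contains $\VV$. The points of $\partial\Os$ are at distance exactly $d$ from $\Ns$, so none of them belongs to $\Ss$. This contradicts Lemma~\ref{Lsep}. \qed

\medskip
\noindent{\bf Proof of Corollary~\ref{C1}.} By Theorem~\ref{T1}\,(iii), the number $\varepsilon_0=\max_{\uu\in\Ks}\|\uu-\VV\|_X$ is positive. Since $\Ks$ is connected, for every $\varepsilon\in(0,\varepsilon_0)$ there is $\uu_\varepsilon\in\Ks$ with $\|\uu_\varepsilon-\VV\|_X=\varepsilon$. Rotations preserve the distance to $\VV$, so no two of these solutions differ by a rotation. They are non-radial, because $\VV$ is the only rotation invariant element of $\Ss$.

Along any sequence $\varepsilon_k\to0$ we have $\uu_{\varepsilon_k}\to\VV$ locally uniformly. By Theorem~\ref{T3}, also $|\uu_{\varepsilon_k}-\VV|\le C(1+|x|)^{-1-\delta}$ for large $k$, with some $\delta>0$. This gives the convergence in $L^2(\R^2)$ and in $L^\infty(\R^2)$. \qed

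\section{Forces without symmetry: proof of Theorem~\ref{T2}}

Suppose that the assertion is false. Then every element of $\Ss$ either has a nonzero limit at infinity or is vortex-like. So the last conclusion of Lemma~\ref{Llim} applies to every limit $\vv$ which occurs in that lemma.

Fix $\cc\in\R^2$. By Leray's theorem (see \cite{Ler} or \cite[Chapter IX]{Ga}), system (\ref{NS}) has a solution with the constant boundary value $\cc$ in every disk $B_k$, $k\ge2$. By Lemma~\ref{Llim}\,(b), a subsequence of these solutions converges to some $\uu^{\cc}\in\Ss$, and $\uu^{\cc}$ tends to $\cc$ at infinity.

Now take nonzero vectors $\cc_k\to\zero$. By Lemma~\ref{Llim}\,(a), a subsequence of $\uu^{\cc_k}$ converges in $X$ to some $\vv\in\Ss$ with $\vv_\infty=\zero$. By our assumption, $\vv$ is vortex-like. Then Theorem~\ref{T3} shows that $\uu^{\cc_k}$ tends to zero at infinity for large $k$ in this subsequence. This contradicts $\cc_k\ne\zero$, and Theorem~\ref{T2} is proved. \qed

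\medskip
\noindent{\bf Proof of Corollary~\ref{C2}.} After rescaling, we may assume that $\vv=\mu\hh$ outside $B_{1/2}$. Let $\omega$ be the vorticity of $\vv$. By (\ref{id}), the field $\vv$ solves (\ref{NS}) with the pressure $-\frac12|\vv|^2$ and the force
\[
\ff=-\nabla^\perp\omega+\omega\vv^\perp,
\]
which vanishes outside $B_{1/2}$. By (\ref{N}) and Lemma~\ref{Lforce}\,(ii) with $\BB=\zero$ and $a=\mu$, this force has zero resultant and torque $4\pi\mu$. Thus $\vv$ is vortex-like, and Theorem~\ref{T2} provides a different $D$-solution vanishing at infinity. \qed

\end{document}
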